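\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cube}{\overline{\square}}
\newcommand{\prism}{\widehat{\Delta}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\TP}{\mathrm{TP}}
\newcommand{\md}{\mathrm{mod}}
\newcommand{\can}{\mathrm{can}}
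\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Hdg}{Hdg}

\title{Kato's ramification filtration and\\ $p$-adic cohomology with modulus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Koizumi, Miyazaki and Saito attached to every reciprocity sheaf a filtration indexed by $\Q$-divisors, and conjectured that on unramified cohomology it is Kato's filtration by the Swan conductor.
We first prove this in all degrees over any perfect field, without resolution of singularities.
We then show that these filtered theories form a motivic spectrum, as the conjecture also predicts.
Finally, we extend prismatic cohomology, syntomic cohomology and topological cyclic homology to modulus pairs over a regular base, and prove that they are representable in the motivic homotopy category with modulus.
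\end{abstract}

\tableofcontents

\section{Introduction}

Let $L$ be a henselian discrete valuation field of characteristic $p>0$.
K.~Kato defined in \cite{Ka} the Swan conductor $\sw(\chi)$ of a class $\chi\in H^{q+1}(L,\Z/p^n(q))$.
It measures the wild ramification of characters when $q=0$ and of Brauer classes when $q=1$, with no assumption on the residue field.
Voevodsky's motives cannot account for this invariant, because these cohomology groups are not $\A^1$-invariant.

\medskip

J.~Koizumi, H.~Miyazaki and S.~Saito built in \cite{KMS} a motivic homotopy theory for pairs $(X,D)$, where $X$ is smooth and $D$ is an effective $\Q$-divisor with simple normal crossing support.
To a reciprocity sheaf $F$ over a perfect field $k$ they attach a sheaf $F_{(X,D)}$ on $X$, which consists of sections over $X-|D|$ with ramification bounded by $D$.
Its definition uses nothing but the transfers of $F$, and its cohomology $F^{\md}$ is representable in their category $\mathrm{mDA}^{\mathrm{eff}}(k)$.
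This applies to the unramified cohomology $\HH^{q+1}$, the Nisnevich sheaf associated with $H^{q+1}_{\text{\'et}}(-,\Z/p^n(q))$, where $p=\mathrm{char}(k)$.
Two questions arise.
\begin{itemize}
\item[Q1.] Is the filtration of $\HH^{q+1}$ so obtained the one defined by Kato?
\item[Q2.] Do Kato's filtrations for varying $q$ deloop one another?
\end{itemize}
Affirmative answers are conjectured in \cite[Conjecture 9.36]{KMS}.
(With coefficients of order prime to $p$, unramified cohomology is $\A^1$-invariant and all classes are tame, so the content of the conjecture is $p$-primary.)
The sheaf $\HH^{q+1}$ is one cohomology sheaf of a syntomic complex, and this leads to a third question.
\begin{itemize}
\item[Q3.] Does syntomic cohomology itself have a version with modulus, in mixed characteristic as well?
\end{itemize}

The answer to Q1 is as follows.

\begin{thm}[Comparison. See Theorem \ref{comparison}]\label{main-1}
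Let $X$ be smooth over a perfect field of characteristic $p$, and let $D=\sum r_iD_i$, with $r_i\in\Q_{>0}$, have simple normal crossing support.
For all $q\ge0$ and $n\ge1$,
\[
\Gamma(X,\HH^{q+1}_{(X,D)})=\{a\in\HH^{q+1}(X-|D|)\mid \sw_{D_i}(a)<r_i\text{ for all }i\}.
\]
In particular, the cohomology of $\HH^{q+1}$ with Kato's filtration is representable in $\mathrm{mDA}^{\mathrm{eff}}(k)$.
\end{thm}

The case $q=0$ is proved in \cite{KMS}, and its non-logarithmic form is due to K.~R\"ulling and S.~Saito \cite{RS}.
For general $q$, S.~Otabe, K.~R\"ulling and L.~Zhang \cite{ORZ} recently treated the first step of the filtration: the classes of motivic conductor at most one are the tame ones.
A.~Krishna and S.~Majumder \cite{KM} described Kato's filtration by a de Rham--Witt complex with poles, which gives its functoriality for normal crossing pairs.

To bound the Swan conductor by the modulus, we push a class forward along $\tau\mapsto\tau^m$.
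This divides the modulus by $m$, a technique used for algebraic cycles by Miyazaki \cite[\S3]{Mi}.
After a suitable base change, the pushforward of a class with too large a Swan conductor is still wild, and this contradicts \cite{ORZ}.
For the converse we need an estimate that is uniform along the boundary of a compactification, where we have no control of the singularities.
We obtain it from the single class $\{a,1+fT\}$ on $X\times\A^1$, a global form of the symbol in Kato's definition (Proposition \ref{uniform}).
The same estimate controls residues, and settles Q2.

\begin{thm}[Delooping. See Theorem \ref{deloop}]\label{main-2}
Let $S^1_t$ be the Tate circle with modulus.
For every $q\ge1$ there is an equivalence
$(\HH^{q})^{\md}\simeq\Omega_{S^1_t}(\HH^{q+1})^{\md}$.
Hence the sheaves $\HH^q$ with Kato's filtration define an object of the stable category $\mathrm{mDA}(k)$.
\end{thm}

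We turn to Q3.
Write $\NN^{\ge i}\prism\{j\}$ for Nygaard completed absolute prismatic cohomology with its Nygaard filtration and Breuil--Kisin twists, and $\Z_p(j)$ for syntomic cohomology \cite{BMS,BL}.

\begin{thm}[Representability. See Theorem \ref{representability}]\label{main-3}
Let $S$ be a regular noetherian scheme and $p$ a prime.
The $p$-complete theories
\[
\NN^{\ge i}\prism\{j\},\quad \Z_p(j),\quad \THH,\quad \TC^-,\quad \TP,\quad \TC
\]
extend from smooth $S$-schemes to pairs $(X,D)$, and the extensions are representable in the stable category $\mathrm{mSH}(S)$ of \cite{KMS}.
If $S$ is the spectrum of a perfect field of characteristic $p$, then
\[
\varinjlim_N\ \Z_p(j)(X,ND)/p^n\simeq R\Gamma_{\text{\rm\'et}}(X-|D|,\Z/p^n(j)).
\]
\end{thm}

Representability with modulus was known for Hodge cohomology \cite{KeM,Ko}, for Hodge--Witt cohomology \cite{Sh}, and for Hochschild and cyclic homology \cite{Sa}, in each case over a field.
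Yamamoto \cite{Ya} defined syntomic complexes with modulus for semistable schemes, in weights less than $p$.
Logarithmic prismatic cohomology is representable in logarithmic motives \cite{BLMP}, but it does not see the multiplicities of $D$.

As in the logarithmic theory \cite{BLPO}, we use descent from rings in which the boundary has compatible $p$-power roots.
We introduce poles by twisting with the Teichm\"uller lifts of these roots.
Frobenius multiplies the order of a pole by $p$, so $\Z_p(j)(X,D)$ involves both $D/p$ and $D$.
We do not compare the resulting filtration with Kato's, and \S\ref{sec-prism} is independent of \S\S\ref{sec-comp}--\ref{sec-deloop}.

\section{The motivic filtration and Kato's filtration}

\subsection{Preliminaries on modulus pairs}

We follow \cite{KMS}.
Let $S$ be a regular noetherian scheme.
An object of $\mathrm{mSm}_S$ is a pair $\XX=(X,D)$, where $X$ is smooth, separated and of finite type over $S$, and Zariski locally $D=\sum r_i\dv(x_i)$ with $r_i\in\Q_{\ge0}$ for \'etale coordinates $x_1,\dots,x_d$ over $S$.
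A morphism $(X,D)\to(X',D')$ is an $S$-morphism $f$ with $f^{-1}|D'|\subset|D|$ and $f^*D'\le D$.
We put
\[
(X,D)\otimes(X',D')=(X\times_SX',\mathrm{pr}_1^*D+\mathrm{pr}_2^*D'),\qquad \cube=(\PP^1,\infty).
\]
An \emph{SNC blow-up} is a morphism $\pi:(\mathrm{Bl}_ZX,\pi^*D)\to(X,D)$, where $Z\subset|D|$ is locally cut out by some of the members of such a system of coordinates.

\begin{dfn}
A presheaf of spectra or complexes on $\mathrm{mSm}_S$ is \emph{motivic} if it satisfies Nisnevich descent and inverts SNC blow-ups and the projections $\XX\otimes\cube\to\XX$.
\end{dfn}

Let $S^1_t$ be $(\PP^1,0+\infty)$, pointed at $1$.
A sequence of motivic presheaves $E_j$ with equivalences $E_j\simeq\Omega_{S^1_t}E_{j+1}$ defines an object of $\mathrm{mSH}(S)$, which represents $E_0$.
For complexes over a field $k$, the motivic presheaves form $\mathrm{mDA}^{\mathrm{eff}}(k)$, and such sequences form $\mathrm{mDA}(k)$.

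\subsection{Definition of the motivic filtration}

Until the end of \S\ref{sec-deloop}, $k$ is a perfect field of characteristic $p>0$.
Let $F$ be a Nisnevich sheaf with transfers over $k$.
Let $\overline X$ be proper, and let $\overline D$ be an effective $\Q$-Cartier divisor on it with smooth complement $U$.
A section $a\in F(U)$ \emph{has modulus} $(\overline X,\overline D)$ if
\[
i_0^*\Gamma^*a=i_1^*\Gamma^*a
\]
for every smooth $Y$ and every prime finite correspondence $\Gamma$ from $Y\times\A^1$ to $U$ such that $\overline D\le\infty$ on the normalized closure of $\Gamma$ in $Y\times\PP^1\times\overline X$.
One calls $F$ a \emph{reciprocity sheaf} if every section has some modulus \cite{KSY}.

A \emph{compactification} of $(X,D)$ is such a pair with $X\subset\overline X$ dense and open and $\overline D=D_1+\Sigma$, where $D_1,\Sigma$ are effective, $D_1|_X=D$ and $|\Sigma|=\overline X-X$.
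Let $\widetilde F(X,D)$ be the group of sections over $X-|D|$ whose modulus can be taken to be a compactification of $(X,D)$.
These groups are functorial for modulus correspondences.
We use only the pullback along morphisms and the transfer
$\nu_*:\widetilde F(X',\nu^*D)\to\widetilde F(X,D)$
along a finite flat morphism $\nu:X'\to X$.

\begin{dfn}
For $\XX=(X,D)\in\mathrm{mSm}_k$, let $F_\XX$ be the sheaf on $X_{\mathrm{Nis}}$ given by
\[
Y\mapsto\bigcup_{0<\varepsilon<1}\widetilde F(Y,(1-\varepsilon)D|_Y),
\]
and put $F^{\md}(\XX)=R\Gamma(X_{\mathrm{Nis}},F_\XX)$.
\end{dfn}

\begin{thm}[\cite{KMS}]\label{KMS}
If $F$ is a reciprocity sheaf, then $F^{\md}$ is motivic.
\end{thm}

\subsection{Unramified cohomology and the Swan conductor}

Fix $n\ge1$ and put $H^{q+1}(-)=H^1_{\text{\'et}}(-,W_n\Omega^q_{\log})$.
The associated Nisnevich sheaf $\HH^{q+1}$ is a reciprocity sheaf \cite[Proposition 3.2]{ORZ}.
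We write $\Cor$ for its transfers between fields and $\{a,b\}$ for the product of a class $a$ with a unit $b$.
They satisfy the usual projection formulas.

The boundary map $\delta:W_n\Omega^q\to H^{q+1}$ kills exact forms.
We set
\[
[w,b_1,\dots,b_q)=\delta(w\dlog[b_1]\cdots\dlog[b_q]),\qquad
\iota=\delta\circ V^{n-1}:\Omega^q\to H^{q+1}.
\]

The Gersten resolution \cite{GS,CHK} has two consequences that we need.
The first is \emph{purity}: for $U$ smooth and connected, $\HH^{q+1}(U)$ is the subgroup of $H^{q+1}(k(U))$ of classes that extend over the henselian local ring at each point of codimension one.
The second is that $\HH^{q+1}$ is also the Zariski sheaf associated with $H^{q+1}$.
For a local ring, $\delta$ is surjective, and $W_n\Omega^q$ is generated modulo exact forms by the forms $w\dlog[b_1]\cdots\dlog[b_q]$.
So every section of $\HH^{q+1}$ is Zariski locally a sum of symbols $[V^j[c],b_1,\dots,b_q)$, with $c$ a function and the $b_i$ units.

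In what follows $L$ is a henselian discrete valuation field of characteristic $p$, with valuation ring $\OO_L$, maximal ideal $\mm_L$, residue field $\kappa$ and normalized valuation $v_L$.
An \emph{extension} of $L$ is again such a field, and its valuation ring dominates $\OO_L$.
We call $L$ \emph{geometric} if $\OO_L$ is the henselian local ring of a smooth $k$-scheme at a point of codimension one.
By Hensel's lemma,
\begin{equation}\label{small}
[w,b_1,\dots,b_q)=0\qquad\text{for }w\in W_n(\mm_L),\ b_i\in L^\times .
\end{equation}

\begin{thm}[Kato {\cite[Theorem 3.2, Proposition 6.3]{Ka}}; see also \cite{KM}]\label{kato}
For $\chi\in H^{q+1}(L)$ and an integer $m\ge0$, the following are equivalent.
\begin{itemize}
\item[\rm(a)] $\sw(\chi)\le m$.
\item[\rm(b)] $\{\chi,1+\mm_L^m\mm_{L'}\}=0$ in $H^{q+2}(L')$ for every extension $L'/L$.
\item[\rm(c)] The same holds for every extension of ramification index one.
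\item[\rm(d)] $\chi$ is a sum of symbols $[V^j[c],b_1,\dots,b_q)$ with $c,b_i\in L^\times$ and $p^{n-1-j}v_L(c)\ge-m$.
\end{itemize}
\end{thm}

A class is \emph{tame} if its Swan conductor is zero.
A tame class $\chi$ has a residue $\partial\chi\in H^q(\kappa)$, which vanishes exactly when $\chi$ extends over $\OO_L$.
For $\chi\in H^q(\OO_L)$ with reduction $\bar\chi$ we have $\partial\{\chi,b\}=v_L(b)\bar\chi$; see \cite[Proposition 6.1]{Ka}.
The description of the graded pieces of the filtration (\cite{Ka}, \cite[Theorem 4.3]{To}), applied at $u=\infty$, shows that for a field $K$ and a variable $u$,
\begin{equation}\label{nonzero}
\iota(u\beta)\ne0\ \text{ in }H^{q+1}(K(u))\qquad\text{if }0\ne\beta\in\Omega^q_K .
\end{equation}

\begin{lem}\label{trace}
Let $L'/L$ be an extension of ramification index $e$.
\begin{itemize}
\item[\rm(1)] For $\chi\in H^{q+1}(L)$ and $b\in L^\times$ we have $\sw(\chi_{L'})\le e\sw(\chi)$ and $\sw\{\chi,b\}\le\sw(\chi)$.
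\item[\rm(2)] If $L'/L$ is finite and $\chi'\in H^{q+1}(L')$ has $\sw(\chi')<e(m+1)$, then $\sw(\Cor\chi')\le m$.
\end{itemize}
\end{lem}

\begin{proof}
Part (1) follows from criterion (b).
For (2), let $M/L$ have ramification index one, and let $M_i$ be the residue fields of $M\otimes_LL'$.
Then $(\Cor\chi')_M$ is a linear combination of the classes $\Cor_{M_i/M}(\chi'_{M_i})$.
An element $b\in1+\mm_M^{m+1}$ lies in $1+\mm_{L'}^{e(m+1)-1}\mm_{M_i}$, so $\{\chi'_{M_i},b\}=0$.
The projection formula gives $\{\Cor\chi',b\}=0$, and criterion (c) applies.
\end{proof}

We also use the following known facts about tame classes.

\begin{thm}\label{tame}
Let $Z$ be a smooth divisor on a smooth $k$-scheme $Y$, and let $a\in\widetilde\HH^{q+1}(Y,Z)$.
\begin{itemize}
\item[\rm(1)] The class $a$ is tame at the generic points of $Z$.
\item[\rm(2)] If $q\ge1$, its residue lies in $\HH^q(Z)$.
\item[\rm(3)] For a field $K\supset k$, a class in $H^{q+1}(K(t))$ that is unramified on $\A^1_K$ and tame at $\infty$ comes from $K$.
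\end{itemize}
\end{thm}

\begin{proof}
Part (1) is contained in \cite[Theorem 2]{ORZ}.
The Gysin sequence of \cite{BRS} gives a map $\widetilde\HH^{q+1}(Y,Z)\to\HH^q(Z)$, and it is shown in \cite[\S\S4--5]{ORZ} that this map is $\partial$ up to sign.
This gives (2).
Part (3) goes back to Izhboldin \cite{Iz}; see \cite[(2.13)]{ORZ}.
\end{proof}

\section{Comparison theorem}\label{sec-comp}

Theorem \ref{main-1} follows from Theorem \ref{KMS} and the next statement, whose proof is completed in \S\ref{pf-comp}.

\begin{thm}\label{comparison}
Let $\XX=(X,\sum r_iD_i)\in\mathrm{mSm}_k$, where the $D_i$ are the components of the divisor $D$, and put $U=X-|D|$.
For $a\in\HH^{q+1}(U)$ the following are equivalent.
\begin{itemize}
\item[\rm(i)] $a$ is a section of $\HH^{q+1}_\XX$.
\item[\rm(ii)] For every geometric $L$ and every $k$-morphism $\rho:\Spec\OO_L\to X$ that sends the generic point into $U$ and the closed point into $|D|$, we have $\sw(\rho^*a)<v_L(D)$.
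\item[\rm(iii)] $\sw_{D_i}(a)<r_i$ for all $i$.
\end{itemize}
\end{thm}

\subsection{A symbol formula}

We need Kato's formula for the refined Swan conductor in a range that goes beyond the leading term.

\begin{lem}\label{formula}
Let $0\le j\le n-1$ and $h=n-1-j$.
Let $c,b_i\in L^\times$ and $z\in\mm_L$, and assume $2v_L(z)+p^hv_L(c)>0$.
Then
\[
[V^j[c],b_1,\dots,b_q,1-z)=\iota\bigl(z\,c^{p^h}\dlog b_1\cdots\dlog b_q\dlog c\bigr).
\]
In particular, this symbol vanishes if $v_L(z)+p^hv_L(c)>0$.
\end{lem}

\begin{proof}
We may assume $q=0$.
We use the expansion
\[
-\dlog[1-z]=\sum_{i\ge1}[z]^{i-1}d[z]+\sum_{s\ge1}\ \sum_{p\nmid i}\tfrac1i\,dV^s[z^i],
\]
which can be checked on ghost components over $\Z_{(p)}$ (cf.\ \cite[\S7]{RS}).
It holds modulo the differential ideal generated by $W_n(z^M\OO_L)$ for each $M$, and for $M$ large the remainder does not contribute to the symbol.
Multiply by $[c]$ and apply $\delta V^j$.
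Since $\delta$ kills exact forms, we obtain
\[
[V^j[c],1-z)=-\sum_{i\ge1}[V^j[cz^i],z)+\sum_{s=1}^{h}\ \sum_{p\nmid i}\tfrac1i\,[V^{j+s}[c^{p^s}z^i],c).
\]
For $0\le s\le h$, the hypothesis gives $v_L(c^{p^s}z^i)>0$ unless $(s,i)=(h,1)$.
By \eqref{small}, only one term remains.
If $h\ge1$ it is $\iota(zc^{p^h}\dlog c)$.
If $h=0$ it is $-\iota(c\,dz)=\iota(z\,dc)$.
The last assertion follows from \eqref{small}.
\end{proof}

Let $\Omega^1_{\OO_L}(\log)\subset\Omega^1_L$ be the $\OO_L$-module generated by $\dlog L^\times$, and define $\Omega^i_{\OO_L}(\log)$ likewise.
By \eqref{small}, $\iota$ kills $\mm_L\Omega^i_{\OO_L}(\log)$.

\begin{cor}\label{omega}
Let $\chi\in H^{q+1}(L)$ have Swan conductor $m\ge1$.
There is a form $\omega\in\mm_L^{-m}\Omega^{q+1}_{\OO_L}(\log)$, not contained in $\mm_L^{1-m}\Omega^{q+1}_{\OO_L}(\log)$, such that
\[
\{\chi,1-z\}=\iota(z\omega)\quad\text{in }H^{q+2}(L')
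\]
whenever $L'/L$ has ramification index $e$ and $2v_{L'}(z)>em$.
\end{cor}

\begin{proof}
Write $\chi$ as in Theorem \ref{kato}(d), and let $\omega$ be the sum of the corresponding forms $c^{p^h}\dlog b_1\cdots\dlog b_q\dlog c$.
Lemma \ref{formula} gives the identity.
If $\omega$ had a pole of order less than $m$, criterion (c) would give $\sw(\chi)\le m-1$.
\end{proof}

\subsection{Bounding the conductor: pushforward along a power map}

\begin{prop}\label{lower}
Let $(X,D)\in\mathrm{mSm}_k$ and $a\in\widetilde\HH^{q+1}(X,D)$.
Let $L$ be geometric, and let $\rho:\Spec\OO_L\to X$ send the generic point into $X-|D|$.
Then $\sw(\rho^*a)\le v_L(D)$.
\end{prop}

\begin{proof}
Put $\chi=\rho^*a$ and $m=\sw(\chi)$, and suppose that $m>v_L(D)$.
Let $\omega$ be as in Corollary \ref{omega}.
For a field $K$, write $K\{\tau\}$ for the fraction field of the henselization of $K[\tau]$ at $(\tau)$.

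\emph{Step 1.}
We construct an extension $L'=K\{\tau\}$ of $L$ over $k$, with $K/k$ finitely generated and with ramification index $e$, and an integer $m'$ such that
\begin{equation}\label{good}
m'\ge v_{L'}(D),\qquad 2m'>em,\qquad
\tau^{m'}\omega\equiv\alpha'+\beta'\dlog\tau \pmod{\tau\,\Omega^{q+1}_{\OO_{L'}}(\log)},
\end{equation}
where $\alpha'\in\Omega_K^{q+1}$ and $0\ne\beta'\in\Omega_K^q$.

Choose a separating transcendence basis $y_1,\dots,y_d$ of $\kappa/k$ and a $k$-isomorphism $L\cong\kappa\{\pi\}$.
Then $\pi^m\omega\equiv\alpha+\beta\dlog\pi$ modulo $\pi$, with $\alpha\in\Omega_\kappa^{q+1}$ and $\beta\in\Omega^q_\kappa$ not both zero.
If $\beta\ne0$, take $L'=L$ and $m'=m$.

If $\beta=0$, write $\alpha=\sum_I\alpha_Idy_I\ne0$.
Put $K=\kappa^{1/p}(T_1,\dots,T_d)$.
By Hensel's lemma there is an embedding $L\to L'=K\{\tau\}$ that induces the inclusion $\kappa\subset K$ on residue fields and satisfies
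\[
\pi\mapsto\tau^e,\qquad y_i\mapsto y_i+T_i\tau .
\]
Since $y_i\in K^p$, it sends $dy_i$ to $\tau(dT_i+T_i\dlog\tau)$.
Put $m'=em-q-1$.
For $e\ge q+2$ we get
\[
\tau^{m'}\omega\equiv\sum_I\alpha_I\bigwedge_{i\in I}(dT_i+T_i\dlog\tau)\pmod\tau .
\]
Here $\beta'=\sum_I\sum_{i\in I}\pm\alpha_IT_i\,dT_{I-\{i\}}$.
This is not zero, because the forms $T_i\,dT_J$ are linearly independent over $\kappa$.
As $m>v_L(D)$, both inequalities in \eqref{good} hold for large $e$.

\emph{Step 2.}
Put $t=\tau^{m'}$, $L_0=K\{t\}$ and $\chi_0=\Cor_{L'/L_0}(\chi_{L'})$.
We show that $\chi_0$ is tame.
We have $\OO_{L'}=\OO_{L_0}[\tau]/(\tau^{m'}-t)$.
So we can spread $\OO_{L_0}$ out to a smooth scheme $Y_0$, with $\dv t$ smooth, in such a way that $\Spec\OO_{L'}\to X$ extends to the cover $\nu:Y\to Y_0$ defined by $\tau^{m'}=t$.
Since $m'\ge v_{L'}(D)$, after shrinking $Y_0$ this extension is a morphism $(Y,\nu^*\dv t)\to(X,D)$.
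Pulling $a$ back and applying $\nu_*$, we see that $\chi_0$ comes from $\widetilde\HH^{q+1}(Y_0,\dv t)$.
It is tame by Theorem \ref{tame}(1).

\emph{Step 3.}
Let $u$ be a new variable.
By Corollary \ref{omega} and \eqref{good}, over $K(u)\{\tau\}$ we have
\[
\{\chi,1-ut\}=\iota(u\alpha')+\{\iota(u\beta'),\tau\}.
\]
Take the corestriction to $K(u)\{t\}$.
The norm of $\tau$ is $\pm t$, so
\[
\{\chi_0,1-ut\}=m'\iota(u\alpha')+\{\iota(u\beta'),\pm t\}.
\]
The left side vanishes because $\chi_0$ is tame.
The right side has residue $\iota(u\beta')$, which is nonzero by \eqref{nonzero}.
This is a contradiction.
\end{proof}

\subsection{Bounding the modulus: a uniform estimate}

\begin{prop}\label{uniform}
Let $X$ be smooth and connected, $0\ne f\in\OO(X)$, $a\in\HH^{q+1}(X[1/f])$ and $x\in X$.
Assume that $\{a,1+fT\}$ extends to a section of $\HH^{q+2}$ over a Zariski neighborhood of $(x,0)$ in $X\times\A^1$.
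Then, after replacing $X$ by a neighborhood of $x$, there is a compactification $(\overline X,\overline E)$ of $(X,\dv f)$ such that
\[
\sw(\rho^*a)\le v_L(\overline E)
\]
for every geometric $L$ and every $k$-morphism $\rho:\Spec L\to X[1/f]$.
\end{prop}

\begin{proof}
Call the extension $\gamma$.
After shrinking $X$, we may assume that $X$ is affine, and that $\gamma$ is a finite sum of symbols $[V^j[c],b_1,\dots,b_{q+1})$ over the ring
\[
A=\OO(X)[T,1/g],
\]
where $g\in1+T\OO(X)[T]$ is a multiple of $1+fT$.
Embed $X$ as a closed subscheme of an affine space.
Let $\overline X$ be its projective closure and $\Sigma$ the hyperplane section at infinity.

Let $\rho$ be given, and let $L'/L$ be an extension, with valuation $v$.
Put $\sigma=v(\Sigma)\ge0$.
A polynomial of degree $l$ in the affine coordinates has valuation at least $-l\sigma$ at $\rho$.
For $\phi\in A$, the difference $\phi-\phi|_{T=0}$ has the form $T\phi_1/g^l$ with $\phi_1\in\OO(X)[T]$.
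So there is an integer $C\ge0$, independent of $\rho$ and $L'$, with the following property.
If $z\in L'$ and $v(z)>C\sigma$, then $g(\rho,z)$ is a unit, and
\[
v(\phi(\rho,0))\ge-C\sigma,\qquad v(\phi(\rho,z)-\phi(\rho,0))\ge v(z)-C\sigma
\]
for each of the finitely many functions $\phi=c,b_i,b_i^{-1}$ that occur in $\gamma$.

Fix an integer $N\ge(p^{n-1}+2)C$ such that $\overline E=\dv f+N\Sigma$ satisfies $\overline E\ge\Sigma$.
Let $v(z)>N\sigma$.
The $i$-th Witt component of $[y]-[y']$ is homogeneous of degree $p^i$ in $y,y'$ and divisible by $y-y'$.
Hence
\[
[c(\rho,z)]-[c(\rho,0)]\in W_n(\mm_{L'}).
\]
Moreover $b_i(\rho,z)/b_i(\rho,0)=1-z_i$ with $v(z_i)>p^{n-1}C\sigma$.
By \eqref{small} and the last assertion of Lemma \ref{formula}, each symbol in $\gamma$ takes the same value at $(\rho,z)$ as at $(\rho,0)$.
Therefore
\[
\{\rho^*a,1+f(\rho)z\}=\gamma(\rho,z)=\gamma(\rho,0)=\{\rho^*a,1\}=0 .
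\]
The elements $f(\rho)z$ are all the elements of $L'$ of valuation greater than $v(\overline E)$.
Theorem \ref{kato}(b) now gives the bound.
\end{proof}

\begin{cor}\label{upper}
In this situation, $a$ has modulus $(\overline X,\lambda\overline E)$ for every rational number $\lambda>1$.
\end{cor}

\begin{proof}
Let $Y$ be smooth and connected, and let $\Gamma$ be a prime correspondence from $Y\times\A^1$ with $\lambda\overline E\le\infty$ on its normalized closure.
Put $K=k(Y)$, and let $L_\infty$ be the henselization of $K(t)$ at $\infty$.
Over $L_\infty$, the class $\Gamma^*a$ is a linear combination of classes $\Cor_{L_i/L_\infty}(\rho_i^*a)$, where the ramification index $e_i$ of $L_i/L_\infty$ satisfies $\lambda v_{L_i}(\overline E)\le e_i$.
Proposition \ref{uniform} gives $\sw(\rho_i^*a)<e_i$.
By Lemma \ref{trace}(2), $\Gamma^*a$ is tame at $\infty$.
By Theorem \ref{tame}(3) it is constant on $\A^1_K$.
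Since $\HH^{q+1}(Y)\subset H^{q+1}(K)$, we conclude that $i_0^*\Gamma^*a=i_1^*\Gamma^*a$.
\end{proof}

\subsection{Proof of the comparison theorem}\label{pf-comp}

Proposition \ref{lower}, applied to $(1-\varepsilon)D$, shows that (i) implies (ii).
Condition (iii) is a special case of (ii).

Assume (iii).
It suffices to prove (i) near a given point $x\in X$.
We may assume that $D=\sum_{i=1}^sr_i\dv(x_i)$, where the coordinates $x_1,\dots,x_s$ vanish at $x$.
Put $m_i=\lceil r_i\rceil-1$, so that $\sw_{D_i}(a)\le m_i<r_i$.
Choose $e$ prime to $p$ with $em_i+1<er_i$ for all $i$.
Let $\nu:X'\to X$ be defined by $y_i^e=x_i$ for $1\le i\le s$.
Then $X'$ is smooth, $\nu$ is finite flat of degree $e^s$, and $x$ has a single preimage $x'$.

Put $f=\prod y_i^{em_i+1}$.
The Swan conductor of $\nu^*a$ along $y_i=0$ is at most $em_i$.
By Theorem \ref{kato}(b), the class $\{\nu^*a,1+fT\}$ vanishes over the henselian field at each generic point of $\{y_i=0\}\times\A^1$.
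By purity it extends over the complement of $1+fT=0$ in $X'\times\A^1$.

Choose $\lambda>1$ and $\varepsilon>0$ with $\lambda\dv f\le(1-\varepsilon)\nu^*D$.
Every neighborhood of $x'$ contains the preimage of a neighborhood of $x$.
So, after shrinking $X$, Corollary \ref{upper} gives
\[
\nu^*a\in\widetilde\HH^{q+1}(X',(1-\varepsilon)\nu^*D).
\]
Applying $\nu_*$, we find $e^sa\in\widetilde\HH^{q+1}(X,(1-\varepsilon)D)$.
Since $e$ is invertible modulo $p^n$, this proves (i).
\qed

\section{Delooping theorem}\label{sec-deloop}

\begin{thm}\label{deloop}
Let $q\ge1$, and let $t$ be the coordinate of $\PP^1$.
The map $b\mapsto\{b,t\}$ induces an equivalence $(\HH^q)^{\md}\to\Omega_{S^1_t}(\HH^{q+1})^{\md}$.
\end{thm}

The main point is that taking a residue does not increase the Swan conductor along the other divisors.

\begin{lem}\label{residue}
Let $(Y,D+Z)\in\mathrm{mSm}_k$, where $Z$ is a smooth divisor having no component in common with $D$.
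If $a$ is a section of $\HH^{q+1}_{(Y,D+Z)}$, then its residue $\partial a$ along $Z$ is a section of $\HH^q_{(Z,D|_Z)}$.
\end{lem}

\begin{proof}
If $D=0$, this is Theorem \ref{tame}(2).
In general that case shows $\partial a\in\HH^q(Z-|D|)$.
By Theorem \ref{comparison}, it remains to bound the Swan conductor of $\partial a$ at a generic point of $Z\cap|D|$.
Near this point $D=r\dv(x)$ for a coordinate $x$.
Put $m=\lceil r\rceil-1$.

Choose $e\ge2$ prime to $p$.
Let $Y'\to Y$ be the cover $y^e=x$, let $Z'$ be the preimage of $Z$, and put $f=y^{em+1}$.
Consider $\{a,1+fT\}$ on the complement of $1+fT=0$ in $Y'\times\A^1$.
As in \S\ref{pf-comp}, it is unramified along $y=0$.
It is tame along $Z'\times\A^1$, by Lemma \ref{trace}(1).
By Theorem \ref{comparison} and the case $D=0$, its residue $\pm\{\partial a,1+fT\}$ extends over a neighborhood of $Z'\times0$ in $Z'\times\A^1$.

Proposition \ref{uniform} now shows that the pullback of $\partial a$ to $Z'$ has Swan conductor at most $em+1$ along $y=0$.
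Since $em+1<e(m+1)$, Lemma \ref{trace}(2) gives $\sw(e\,\partial a)\le m$.
Hence $\sw(\partial a)\le m<r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{deloop}]
Let $\XX=(X,D)$, and let $i:X\to X\times\PP^1$ be the zero section.
By Lemma \ref{residue} we have a sequence of sheaves
\[
0\to\HH^{q+1}_{\XX\otimes\cube}\to\HH^{q+1}_{\XX\otimes(\PP^1,0+\infty)}\xrightarrow{\ \partial\ }i_*\HH^q_\XX\to0 .
\]
It is left exact, by purity and condition (iii) of Theorem \ref{comparison}.
Let $b$ be a section of $\HH^q_\XX$ over an \'etale $X$-scheme $X'$.
The same condition and Lemma \ref{trace}(1) show that $\{b,t\}$ is a section of the middle sheaf over $X'\times\PP^1$, and its residue is $b$.
So the sequence is exact, and $\{-,t\}$ splits the associated triangle of cohomology complexes.
By Theorem \ref{KMS}, the first term of this triangle is $(\HH^{q+1})^{\md}(\XX)$.
We obtain a natural decomposition
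\[
(\HH^{q+1})^{\md}(\XX\otimes(\PP^1,0+\infty))\simeq(\HH^{q+1})^{\md}(\XX)\oplus(\HH^q)^{\md}(\XX).
\]
Since $\{b,1\}=0$, restriction to $t=1$ is the first projection, and its fiber is the second summand.
\end{proof}

\section{Prismatic cohomology and topological cyclic homology with modulus}\label{sec-prism}

In this section $S$ is a regular noetherian scheme, $p$ is a prime, and all invariants are $p$-completed.
For a pair $(X,D)$ we put $D^-=\lceil D\rceil-|D|$.

\begin{thm}\label{representability}
The presheaves $\NN^{\ge i}\prism\{j\}$, $\Z_p(j)$, $\THH$, $\TC^-$, $\TP$ and $\TC$ on $\mathrm{mSm}_S$ of Definition \ref{def-prism} have the following properties.
\begin{itemize}
\item[\rm(1)] They are motivic, and representable in $\mathrm{mSH}(S)$.
\item[\rm(2)] Their values at $(X,\emptyset)$ are the usual invariants of the $p$-adic completion of $X$.
\item[\rm(3)] $(\prism/\NN^{\ge1}\prism)(X,D)\simeq R\Gamma(X,\OO(D^-))^\wedge_p$.
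\item[\rm(4)] If $S$ is the spectrum of a perfect field of characteristic $p$, restriction induces an equivalence
\[
\varinjlim_N\ \Z_p(j)(X,ND)/p^n\simeq R\Gamma_{\text{\rm\'et}}(X-|D|,W_n\Omega^j_{\log})[-j]\qquad(j\ge0).
\]
\end{itemize}
\end{thm}

\subsection{Definition of the theories}

Let $R$ be a quasiregular semiperfectoid ring.
By \cite[\S7]{BMS}, the spectra $\THH(R)$, $\TC^-(R)$ and $\TP(R)$ are even, with
\[
\pi_{2i}\THH=\NN^i,\qquad \pi_{2j}\TC^-=\NN^{\ge j}\prism\{j\},\qquad \pi_{2j}\TP=\prism\{j\}.
\]
The Nygaard filtration of $\prism\{j\}$ is complete, and its graded pieces are the $R$-modules $\NN^i$ for $i\ge0$, with $\NN^0=R$.

Let $R^\flat=\varprojlim_{x\mapsto x^p}R$, viewed as a multiplicative monoid, and let $x\mapsto x^\sharp$ be its projection to $R$.
The ring $\mathbb F_p[R^\flat]$ is perfect, so $\THH(\Sph[R^\flat])\to\Sph[R^\flat]$ is a $p$-adic equivalence.
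Thus $\THH(R)$ is an $S^1$-equivariant algebra over $\Sph[R^\flat]$ with the trivial action.
The map $\can:\TC^-(R)\to\TP(R)$ is $\Sph[R^\flat]$-linear, and the Frobenius $\varphi:\TC^-(R)\to\TP(R)$ is semilinear for $x\mapsto x^p$; see \cite[Lemma IV.3.1]{NS} and \cite[\S11]{BMS}.
By a \emph{coefficient system} we mean a functor $\FF$ that assigns an $\Sph[R^\flat]$-module to each such $R$.
All the spectra and groups above are coefficient systems.

Let $X$ be smooth over $S$, and let $B$ be a relative simple normal crossing divisor with components $B_1,\dots,B_s$.
We define a category $\QQ(X,B)$.
An object consists of
\begin{itemize}
\item a quasiregular semiperfectoid ring $R$ and a morphism $\xi:\Spec R\to X$;
\item for each $i$, a generator $g_i$ of $\xi^*\OO(B_i)$ and an element $t_i\in R^\flat$ such that $t_i^\sharp g_i$ is the canonical section.
\end{itemize}
A morphism $(R,\xi,g,t)\to(R',\xi',g',t')$ is a ring homomorphism compatible with $\xi$ and $\xi'$, together with units $u_i\in R'^\flat$ such that $g_i=u_i^\sharp g_i'$ and $t_i'=u_it_i$.

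For $E=\sum a_iB_i$ with $a_i\in\Z_{\ge0}$, write $t^E=\prod t_i^{a_i}$, and similarly $u^E$.
Let $M(E)$ be the free $R^\flat$-set on one symbol $g^E$.
A morphism acts by $g^E\mapsto u^Eg'^E$.
There are natural maps
\begin{equation}\label{maps}
M(E)\to M(E'),\ \ g^E\mapsto t^{E'-E}g^{E'}\quad(E\le E'),\qquad
M(E)\to M(pE),\ \ xg^E\mapsto x^pg^{pE}.
\end{equation}
For a coefficient system $\FF$ we put
\[
\FF(X,B,E)=\varprojlim_{\QQ(X,B)}\ \FF(R)\otimes_{\Sph[R^\flat]}\Sph[M(E)],
\]
where the limit is a homotopy limit.

Let $f:X\to X'$ satisfy $f^{-1}(B')\subset B$, and write $f^*B'_l=\sum a_{li}B_i$.
The formulas $g'_l=\prod g_i^{a_{li}}$ and $t'_l=\prod t_i^{a_{li}}$ define a functor $\QQ(X,B)\to\QQ(X',B')$, under which $M(E')$ pulls back to $M(f^*E')$.
So $\FF(X,B,E)$ is contravariant for those $f$ that also satisfy $f^*E'\le E$.
For a morphism $f:(X,D)\to(X',D')$ in $\mathrm{mSm}_S$, the divisor $f^*(D'^-)$ is integral and at most $(1-\varepsilon)D$ for some $\varepsilon>0$.
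Hence $f^*(D'^-)\le D^-$.

\begin{dfn}\label{def-prism}
For a coefficient system $\FF$ and $(X,D)\in\mathrm{mSm}_S$, put $\FF(X,D)=\FF(X,|D|,D^-)$.
Since $p\,(D/p)^-\le D^-$, the maps \eqref{maps} allow us to define
\begin{align*}
\Z_p(j)(X,D)&=\fib\bigl(\varphi-\can:\NN^{\ge j}\prism\{j\}(X,D/p)\to\prism\{j\}(X,D)\bigr),\\
\TC(X,D)&=\fib\bigl(\varphi-\can:\TC^-(X,D/p)\to\TP(X,D)\bigr).
\end{align*}
\end{dfn}

\subsection{Reduction to Hodge cohomology}

For $a,b\ge0$ put
\[
\Hdg^{a,b}(X,B,E)=R\Gamma\bigl(X,\ L\Omega^a_{S/\Z}\otimes_{\OO_S}\Omega^b_{X/S}(\log B)(E)\bigr)^\wedge_p .
\]

\begin{prop}\label{devissage}
As a functor of $(X,B,E)$, the complex $\NN^i(X,B,E)$ is obtained from the functors $\Hdg^{a,b}$ by finitely many shifts and extensions.
For $i=0$ it is $\Hdg^{0,0}$.
\end{prop}

\begin{proof}
The monoid $R^\flat$ acts on $\NN^i(R)$ through $R$, so the twist by $M(E)$ is the tensor product with $\xi^*\OO(E)$.
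By \cite[Remark 5.5.8 and Theorem 5.6.2]{BL}, $\NN^i(R)$ is the fiber of a natural $R$-linear map from the $i$-th to the $(i-1)$-st step of the conjugate filtration of the diffracted Hodge complex.
The graded pieces of that filtration are the complexes $(L\Omega^q_{R/\Z})^\wedge_p[-q]$.
So it suffices to treat the limit over $\QQ(X,B)$ of $(L\Omega^q_{R/\Z})^\wedge_p\otimes\xi^*\OO(E)$.

Let $Y\to X$ be the $\mathbb G_m^s$-torsor of generators of the $\OO(B_i)$.
The canonical sections define a morphism $Y\to\A^s_S$.
It is smooth, and its sheaf of relative differentials is the pullback of $\Omega^1_{X/S}(\log B)$.
Put
\[
P=\Spec\Z[t_1^{1/p^\infty},\dots,t_s^{1/p^\infty}],\quad
G=\Spec\Z[u_1^{\pm1/p^\infty},\dots,u_s^{\pm1/p^\infty}],\quad
Y_\infty=Y\times_{\A^s}P .
\]
The objects of $\QQ(X,B)$ with a given ring $R$ form the action groupoid of $G(R)$ on $Y_\infty(R)$.
The schemes $Y^m=Y_\infty\times G^m$ are smooth over $S\times P\times G^m$, so their $p$-adic completions are quasisyntomic.
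By flat descent for the cotangent complex \cite[Theorem 3.1 and Proposition 4.31]{BMS}, the limit in question is the totalization of
\[
R\Gamma(Y^\bullet,L\Omega^q_{Y^\bullet/\Z}\otimes\OO(E))^\wedge_p .
\]

The complex $L\Omega^q_{Y^\bullet/\Z}$ has a finite filtration with graded pieces $L\Omega^a_{S/\Z}\otimes L\Omega^b_{Y^\bullet/S}$, where $a+b=q$.
The scheme $P\times G^m$ is flat over $\Z$ with perfect reduction, so its cotangent complex vanishes after $p$-completion.
Therefore $L\Omega^b_{Y^\bullet/S}$ agrees after $p$-completion with the pullback of $\Omega^b_{X/S}(\log B)$, compatibly with the simplicial structure.
Finally, $Y_\infty$ is affine over $X$, the group $G$ is diagonalizable, and the $G$-invariant functions on $Y_\infty$ are those of $X$.
Hence the totalization of the graded piece is $\Hdg^{a,b}(X,B,E)$.
Each step is natural in $(X,B,E)$.
\end{proof}

\subsection{Invariance of Hodge cohomology}

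Over a field, the next statement is contained in \cite{KeM,Ko}.
We give a proof that works over $S$.

\begin{prop}\label{hodge}
For a rational number $0<\lambda\le1$, the presheaf $(X,D)\mapsto\Hdg^{a,b}(X,|D|,(\lambda D)^-)$ is motivic.
\end{prop}

\begin{proof}
Nisnevich descent holds for quasi-coherent cohomology.
Cube invariance follows from $(\lambda\cdot\infty)^-=0$ and $\Omega^1_{\PP^1}(\log\infty)\cong\OO(-1)$.

For an SNC blow-up $\pi:X'\to X$ we may assume $\lambda=1$.
We show that
\begin{equation}\label{BI}
\Omega^b_{X/S}(\log|D|)(D^-)\to R\pi_*\Omega^b_{X'/S}(\log|\pi^*D|)((\pi^*D)^-)
\end{equation}
is an equivalence.
By base change and the K\"unneth formula we may assume that $S=\Spec\Z$, that $X=\A^c$ with $c\ge2$, that the center is the origin, and that $D=\sum_{i\in I}r_i\dv(x_i)$ with $r_i>0$ and $I\ne\emptyset$.
The exceptional divisor $H$ has multiplicity $\sum r_i$ in $\pi^*D$.
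Hence
\[
(\pi^*D)^-=\pi^*(D^-)+lH\qquad\text{with }0\le l<|I| .
\]
By the projection formula we may cancel $D^-$ and $\pi^*(D^-)$ in \eqref{BI}.

Consider the forms $x^\mu\dlog x_K$, where $\mu\in\Z^c$ and $K\subset\{1,\dots,c\}$ has $b$ elements.
Put
\[
J_0(\mu,K)=\{h\mid\mu_h<0\}\cup\{h\in K-I\mid\mu_h=0\}.
\]
For a nonempty set $J$ of indices, let $X'_J$ be the intersection of the standard charts of $X'$ indexed by $J$.
The torus-invariant prime divisors of $X'_J$ are $H$ and the strict transforms of $x_h=0$ for $h\notin J$.
So the sections of $\Omega^b_{X'}(\log|\pi^*D|)(lH)$ over $X'_J$ have as a basis the forms with
\[
\textstyle\sum_h\mu_h\ge-l\qquad\text{and}\qquad J_0(\mu,K)\subset J .
\]
The alternating \v Cech complex is thus a direct sum over the pairs $(\mu,K)$ with $\sum\mu_h\ge-l$.
The summand for $(\mu,K)$ has one copy of $\Z$ for each nonempty $J\supset J_0$.

If $J_0$ is empty, the summand has cohomology $\Z$ in degree zero.
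These forms are a basis of $\Omega^b_X(\log|D|)$.
If $J_0$ is a nonempty proper subset of $\{1,\dots,c\}$, the summand is acyclic.
If $J_0=\{1,\dots,c\}$, then $\sum\mu_h\le-|I|<-l$, so this case does not occur.
\end{proof}

\subsection{End of proof of the representability theorem}

Part (2) is quasisyntomic descent \cite{BMS}, and (3) is the case $i=0$ of Proposition \ref{devissage}.

We prove (1).
Call a coefficient system $\FF$ \emph{good} if $(X,D)\mapsto\FF(X,\lambda D)$ is motivic for all rational $0<\lambda\le1$.
Good systems are closed under shifts, extensions and limits.
By Propositions \ref{devissage} and \ref{hodge}, each $\NN^i$ is good.
By completeness, so is $\NN^{\ge i}\prism\{j\}$.
The system $\THH$ is good as the limit of its Postnikov tower, and hence so is $\TC^-=\THH^{hS^1}$.
The cofiber of $\can$ is connective and even, with homotopy groups $\prism\{j\}/\NN^{\ge j}\prism\{j\}$.
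It is therefore good, and so is $\TP$.
Taking $\lambda=1$ and $\lambda=1/p$, we see that $\Z_p(j)$ and $\TC$ are motivic.

It remains to deloop.
As a Zariski sheaf, $(\PP^1,\emptyset)$ is the homotopy pushout of
\[
(\PP^1,0)\leftarrow(\PP^1,0+\infty)\to(\PP^1,\infty),
\]
as one checks over the complements of $0$ and of $\infty$.
Both ends are isomorphic to $\cube$.
So $\Omega_{\PP^1}=\Omega_{S^1_t}[-1]$ on motivic presheaves.
Let $\FF$ be one of $\NN^{\ge i}\prism\{j\}$, $\THH$, $\TC^-$, $\TP$.
From the definition and descent,
\[
\FF(\XX\otimes(\PP^1,\emptyset))=\varprojlim_{\QQ(X,|D|)}\FF(\PP^1_R)\otimes_{\Sph[R^\flat]}\Sph[M(D^-)] .
\]
We apply the projective bundle formula to each $\PP^1_R$.
For prismatic cohomology it is given by multiplication by the syntomic class $c_1(\OO(1))$ \cite[\S9.1]{BL}.
For $\THH$, $\TC^-$ and $\TP$ it is given by multiplication by the class of $1-[\OO(-1)]$ in $\TC_0$.
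These classes are defined over $\Z$ and vanish at the base point, and multiplication by them commutes with $\varphi$, $\can$ and the maps \eqref{maps}.
We obtain
\[
\NN^{\ge i}\prism\{j\}\simeq\Omega_{S^1_t}\NN^{\ge i+1}\prism\{j+1\}[1],\qquad
\Z_p(j)\simeq\Omega_{S^1_t}\Z_p(j+1)[1],
\]
and $\FF\simeq\Omega_{S^1_t}\FF[-1]$ for $\FF=\THH,\TC^-,\TP,\TC$.
This proves (1).

For (4) we may assume $n=1$.
Put $U=X-|D|$.
By \cite[\S8]{BMS}, the right side of (4) is $\Z_p(j)(U,\emptyset)/p$.
Since $U\to X$ is affine, Proposition \ref{devissage} shows that
\begin{equation}\label{colim}
\varinjlim_N\NN^i(X,ND)\simeq\NN^i(U,\emptyset)\qquad\text{for all }i .
\end{equation}
All rings in $\QQ(X,|D|)$ now have characteristic $p$.
For such a ring, $\prism$ is $p$-torsion free, the twists are trivial, and the Frobenius of $\NN^{\ge j}\prism\{j\}$ is divisible by $p$ on $\NN^{\ge j+1}\prism\{j\}$ \cite[\S8]{BMS}.
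So we have a commutative square
\[
\begin{array}{ccc}
\NN^{\ge j+1}\prism\{j\}(X,ND/p)/p&\longrightarrow&\NN^{\ge j+1}\prism\{j\}(X,ND)/p\\
\downarrow&&\downarrow\\
\NN^{\ge j}\prism\{j\}(X,ND/p)/p&\xrightarrow{\ \varphi-\can\ }&\prism\{j\}(X,ND)/p ,
\end{array}
\]
whose top arrow is the negative of the map that enlarges the modulus.
The top arrow becomes an equivalence in the colimit over $N$, and it is an equivalence in the corresponding square for $(U,\emptyset)$.
In both cases, then, the fiber of the bottom arrow is the fiber of the induced map between the vertical cofibers.
These cofibers are finite extensions of the $\NN^i/p$ with $i\le j$, and (4) follows from \eqref{colim}.
\qed

\end{document}
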